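\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\def \Z{{\mathbb Z}}
\def \Q{{\mathbb Q}}
\def \N{{\mathbb N}}
\def \F{{\mathbb F}}
\def \A{{\mathbb A}}
\def \K{{\mathbb K}}
\def \X{{\cal X}}
\def \U{{\cal U}}
\def \e{\varepsilon}

\begin{document}

\title{Existence of Zariski-dense orbits over function fields of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Consider a variety $X$ of dimension $d$ over an algebraically closed field $k_0$ of characteristic zero, and a dominant rational self-map $f$ of $X$ with no non-constant invariant rational function. When $k_0$ is uncountable, $f$ has a Zariski-dense orbit by \cite{AC}, and it is conjectured that this holds for every $k_0$ (\cite{MS}, \cite{ABR}). The difficulty is that countably many invariant subvarieties, of unbounded degrees, might cover $X(k_0)$. Amerik \cite{A} excluded this for subvarieties of dimension zero, by constructing an invariant $p$-adic neighbourhood in which they are rare.

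Over $\bar\Q$, dense orbits are known to exist, for instance, for endomorphisms of smooth projective surfaces \cite{X1}, under conditions on the dynamical degrees which cover many threefolds (\cite{MW}, \cite{MX}), and when $f$ has a fixed point with multiplicatively independent multipliers \cite{ABR}. The last condition never holds for a symplectic map. If transcendental coordinates are allowed, a dense orbit always exists over an algebraically closed extension of $k_0$ of transcendence degree $d$ (\cite{X2}, Proposition 1.7).

This note shows that, outside an explicit degenerate situation, {\it one} transcendental element is enough in any dimension. The main result, Theorem \ref{main}, concerns a map over a non-archimedean field of any characteristic. It gives a condition on the reduction under which a residue class contains an open set of points, all with Zariski-dense orbit.

Suppose for example that $f$ is cohomologically hyperbolic, that is, one of its dynamical degrees is larger than all the others. Suppose also that the periodic points having a root of unity among their multipliers are not Zariski-dense. Then $f$ has a dense orbit over every algebraically closed field strictly containing $k_0$ (Corollary \ref{hyp}). For a symplectic map, the hypothesis on all periodic points can be replaced by a hypothesis on a single one, which is the symplectic version of the condition in \cite{ABR} (Corollary \ref{sympl}). In both cases, if $k_0=\bar\Q$ and $X$ is rationally connected, rational points are potentially dense on $X$.

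These results fall short of the conjecture in two ways. They give no dense orbit over $\bar\Q$ itself, since all the residue classes in question are degenerate when the residue field is $\bar\F_p$. And we do not know whether the hypothesis on multipliers holds for every cohomologically hyperbolic map. In positive characteristic, degenerate residue classes cannot be treated by a purely analytic argument. Indeed, Theorem \ref{example} gives an analytic automorphism of the bidisc over $\bar\F_p((t))$, of infinite order and congruent to the identity, for which all algebraic points are periodic. This disproves Conjecture 1.1 of Xie \cite{X2}, which is the analogue in characteristic $p$ of the local step of \cite{A}.

The starting point is the idea, used in \cite{ABR}, that the multipliers at a fixed point generate a torus preserving all invariant subvarieties. We find a similar torus at the generic point of a periodic subvariety $Y$ of the reduction, inside the Galois group of the normal variational equation (compare \cite{CR}). It moves a point of our residue class towards the boundary, with bounded distortion. In the limit, the point reduces to the generic point of a subvariety larger than $Y$, and one starts again. Since there are at most $d$ steps, the outcome survives a small perturbation of the initial point.

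\

By a {\it valued field} we mean an algebraically closed field $E$, complete for a non-trivial non-archimedean absolute value. We write $E^\circ$ for its valuation ring. Two valued fields containing a common subfield, with the same absolute value on it, embed over that subfield into a third one. We shall enlarge valued fields freely. For mixed characteristic we need tilting, which has been applied to dynamics in \cite{X4}.

\begin{theo}\label{tilt} (\cite{S}, Sections 3 and 5) Let $k$ be a valued field of characteristic $0$ and residue characteristic $p>0$. For a valued field $\K\supset k$, the set $\K^\flat=\varprojlim_{x\mapsto x^p}\K$ is naturally a valued field of characteristic $p$. The functor $\K\mapsto\K^\flat$ is an equivalence between valued fields over $k$ and valued fields over $k^\flat$. The first projection $a\mapsto a^\sharp$ is multiplicative and preserves absolute values. For $|p|\leq\theta<1$, it induces a ring isomorphism between the quotients of $\K^{\flat\circ}$ and $\K^\circ$ by the elements of absolute value $\leq\theta$.
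\end{theo}

In equal characteristic we put $\K^\flat=\K$ and $a^\sharp=a$. Only this case is needed for the corollaries.

For an ultrafilter $\omega$ on $\N$, let $E_\omega$ be the ring of bounded sequences in $E$ modulo those tending to zero along $\omega$. It is a valued field, and $(\K^\flat)_\omega$ embeds in $(\K_\omega)^\flat$ compatibly with $\sharp$. A sequence of $E^\circ$-points $\gamma_n$ of a scheme of finite presentation defines an $E_\omega^\circ$-point $\lim_\omega\gamma_n$. The ordinary ultrapower of a field $K$ is denoted by $K^\omega$.

\medskip

Now fix a valued field $k$ with residue field $\kappa$. Let $\X$ be a smooth separated $k^\circ$-scheme of finite presentation, whose generic fiber $X$ and special fiber $\bar X$ are irreducible of dimension $d$. Let $\U\subset\X$ be a quasi-compact open subset and let $f:\U\to\X$ be an \'etale morphism. A point of $\bar X$ is {\it good} if its whole forward orbit stays in $\U$. A generization of a good point is good. A {\it periodic subvariety} is an irreducible closed subset of $\bar X$ whose generic point is good and periodic.

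Let $Y\neq\bar X$ be a periodic subvariety of period $m$. Take an algebraically closed field $K\supset\kappa$ and a point $a\in Y(K)$ which is generic over $\kappa$. Since $f^m$ is \'etale, it pushes forward the conormal vectors of $Y$. We call $Y$ {\it degenerate} in either of the following cases:

(i) the $f^m$-orbit of $a$ is not Zariski-dense in $Y_K$;

(ii) for some $K$, the $f^m$-orbit of some non-zero conormal vector at $a$ has Zariski closure of dimension $\leq\dim Y$ in the conormal bundle.

For example, a periodic point is degenerate exactly when one of its multipliers is a root of unity.

\begin{theo}\label{main} Let $y\in\bar X(\kappa)$ be a good point whose orbit meets no degenerate subvariety. Then the residue class of $y$ in $\X(k^\circ)$ contains a non-empty open set, every point of which has Zariski-dense orbit in $X$.
\end{theo}

Choose a coefficient field $\kappa\subset k^{\flat\circ}$. By finite presentation, there is $\pi\in k^\circ$ with $|\pi|<1$ such that, modulo $\pi$, the triple $(\X,\U,f)$ is obtained from its special fiber by base change from $\kappa$. In mixed characteristic we take $|\pi|\geq|p|$. If the triple itself comes from $\kappa$, we take $\pi=0$. For $|\pi|\leq\theta<1$, it now makes sense to say that a point of $\X(\K^\circ)$ and a point of $\bar X(\K^{\flat\circ})$ {\it agree up to $\theta$}.

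An {\it arc} is a point $\gamma\in\bar X(E^\circ)$, where $E$ is a valued field with $\kappa\subset E^\circ$. Its {\it center} is the point of the $\kappa$-scheme $\bar X$ underlying its reduction. The residue class of a point $a$ is denoted by $B(a)$. \'Etale coordinates identify it with the open unit polydisc. So do formal coordinates at $a$, if $a$ is defined over a subfield of $E^\circ$. An \'etale map induces isometric analytic isomorphisms between residue classes.

Let $0<\e<1$. A point $x\in\X(\K^\circ)$ is an {\it $\e$-copy} of $\gamma$ if there are a $\kappa$-embedding $\iota:E\to\K^\flat$ and a number $\nu>0$ such that $|\iota(\cdot)|=|\cdot|^\nu$, $\e^\nu\geq|\pi|$, and $x$ agrees with $\iota(\gamma)$ up to $\e^\nu$. An $\e$-copy is also an $\e'$-copy for $\e\leq\e'<1$.

A closed subset $Z\subset X$, defined over $k$, is {\it invariant} if $Z\neq X$ and $f(Z\cap\U)\subset Z$. We call $\gamma$ {\it stable} if, for some $\e$, no invariant subset contains an $\e$-copy of $\gamma$. By Theorem \ref{tilt}, stability is unaffected by enlarging $E$. An arc centered at the generic point of $\bar X$ is stable: the reduction of any copy has transcendence degree $d$ over $\kappa$, so the copy has transcendence degree $d$ over $k$.

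\begin{lemm}\label{limit} Let $\gamma$ and $\gamma_n$, $n\in\N$, be arcs over $E$, and let $C\geq1$. Suppose that an invariant subset containing an $\e$-copy of $\gamma$, with $\e<1/C$, always contains $C\e$-copies of all the $\gamma_n$, relative to a single embedding $\iota$. If $\lim_\omega\gamma_n$ is stable, then so is $\gamma$.
\end{lemm}

{\it Proof:} The limit of these copies lies in the same invariant subset, and it is a $C\e$-copy of $\lim_\omega\gamma_n$.

\medskip

The lemma applies, with $C=1$, to $\gamma_n=f^n(\gamma)$ when the center of $\gamma$ is good.

We next construct local symmetries of the invariant subsets. Let $Y$, $m$ and $a\in Y(K)$ be as above, let $L=K^\omega$, and let $b\in Y(L)$ be the class of the sequence $f^{mn}(a)$. The Taylor expansions of the maps $f^{mn}$ at $a$ define an isomorphism $F$ over $L$ between the formal neighbourhoods of $a$ and $b$ in $\bar X$. It preserves $Y$. We call $F$ a {\it limit iterate} at $a$.

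\begin{lemm}\label{lift} Let $j:L\to\K^{\flat\circ}$ be any $\kappa$-embedding. After enlarging $\K$, there is an isomorphism $\tilde F$ between the residue classes of $j(a)$ and $j(b)$ in $\X$ with the following properties. It is given by power series over $\K^\circ$, it agrees with $j(F)$ modulo $\pi$, and for every invariant $Z$ one has $x\in Z$ if and only if $\tilde F(x)\in Z$.
\end{lemm}

{\it Proof:} We begin with a remark. Let $M\supset\kappa$ be a field and $j:M\to\K^{\flat\circ}$ a $\kappa$-embedding. If $l_i\in M$ are linearly independent over $\kappa$ and $c_i\in k^\flat$, then $|\sum c_ij(l_i)|=\max|c_i|$. So the absolute value induced on $M\otimes_\kappa k^\flat$ does not depend on $j$. By Theorem \ref{tilt}, any two such embeddings, into $\K_1^{\flat\circ}$ and $\K_2^{\flat\circ}$, become equal in the tilt of some common extension of $\K_1$ and $\K_2$ over $k$. In particular it suffices to prove the lemma for one $j$.

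Embed $K$ over $\kappa$ into some $\K^{\flat\circ}$, and lift $a$ modulo $\pi$ to $\tilde a\in\X(\K^\circ)$. We claim that $f^{mn}$ maps $Z\cap B(\tilde a)$ {\it onto} $Z\cap B(f^{mn}\tilde a)$. These analytic sets have finitely many irreducible components, since a suitable projection makes the trace of each component of $Z$ finite over a polydisc of the same dimension. The number of their components of each dimension is unchanged by extension of the valued field \cite{C}. It is the same for both sets, by the remark applied to the two embeddings of $\kappa(Y)$ given by $a$ and $f^{mn}(a)$. As $f^{mn}$ is an isomorphism of residue classes mapping the first set into the second, the claim follows.

Let $\tilde F$ be the limit over $\K_\omega$ of the Taylor expansions of $f^{mn}$ at $\tilde a$. It agrees with $F$ modulo $\pi$, for the natural embedding of $L$ into $(\K_\omega)^{\flat\circ}$. One has $\tilde F(\lim_\omega x_n)=\lim_\omega f^{mn}(x_n)$, and similarly for the inverse. By Hensel's lemma, a smooth $\K_\omega$-point of $Z$ is a limit of $\K$-points of $Z$. Smooth points being dense, the claim shows that both $\tilde F$ and its inverse map $Z$ into $Z$. This equality of analytic subsets persists over larger fields.

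\medskip

Call an automorphism $g$ of the formal neighbourhood of a point $a\in\bar X(K)$ {\it liftable} if the following holds. For every $\kappa$-embedding $K\to\K^{\flat\circ}$, after enlarging $\K$, it agrees modulo $\pi$ with an automorphism of the residue class which is given by power series over $\K^\circ$ and preserves all invariant subsets.

\begin{lemm}\label{galois} Let $Y\neq\bar X$ be a non-degenerate periodic subvariety. For a suitable $K$ and a generic point $a\in Y(K)$, there is a liftable automorphism $g$ at $a$ which preserves $Y$, and which has an eigenvalue on the conormal space of $Y$ that is not a root of unity.
\end{lemm}

{\it Proof:} Let $c$ be the codimension of $Y$. The map $f^m$ acts on the bundle of bases of the conormal spaces over the smooth locus of $Y$, commuting with the right action of $GL_c$. Call a basis {\it general} if its base point is generic in $Y$ over $\kappa$. For a general basis $e$, let $P(e)$ be the Zariski closure of its forward orbit.

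Two general bases differ by a field automorphism over $\kappa$ and an element of $GL_c$. So all the sets $P(e)$ have the same number of components of each dimension. If $e'\in P(e)$ is general, then $P(e')\subset P(e)$, and therefore $P(e')=P(e)$.

Fix a general basis $e$, defined over an algebraically closed field $K_0$, with base point $a$. Put $P=P(e)$ and $G=\{h\in GL_c\mid Ph=P\}$. If $e'$ and $e'h$ are general and lie in $P$, then $Ph=P(e')h=P(e'h)=P$. Thus the non-empty fibers of $P$ over points generic over $\kappa$ are $G$-orbits. Every component of $P$ contains a general basis, so this applies over the image of its generic point.

The identity component $G^0$ is not unipotent. Otherwise there would be a vector $v\neq0$ with $Gv$ finite. The orbit of the conormal vector $ev$ would then lie in the set $Pv$, of dimension $\leq\dim Y$, and $Y$ would be degenerate. Hence the characteristic polynomial is not constant on $G^0$, and a generic element of $G^0$ has an eigenvalue which is not a root of unity.

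Choose $\omega$ so that the limit iterate $F$, defined over $L=K_0^\omega$, sends $e$ to a point $e'$ which is generic over $K_0$ in a component of $P$. Let $b$ be its base point. Then $e'$ is generic in $e'G^0$ over $\overline{K_0(b)}$. So is $e'h$, if $h\in G^0$ is generic over $L$. Hence there are an algebraically closed field $K\supset L(h)$ and an embedding $j:L\to K$ over $\overline{K_0(b)}$ with $j(e')=e'h$. The automorphism $g=F^{-1}\circ j(F)$ preserves $Y$ and sends $e$ to $eh$. It is liftable by Lemma \ref{lift}.

\medskip

Let $g$ be a liftable automorphism at $a\in\bar X(K)$. Choose formal coordinates $z_1,\dots,z_d$ at $a$ which are eigenvectors of the semisimple part of $g$. Let $\chi_1,\dots,\chi_d$ be the eigenvalues and $\Gamma\subset K^*$ the group they generate. Suppose $K\subset E^\circ$. For a homomorphism $s:\Gamma\to E^*$ and an arc $\gamma\in B(a)$, let $s\cdot\gamma$ be the arc with coordinates $s(\chi_i)z_i(\gamma)$, provided that these have absolute value $<1$.

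\begin{lemm}\label{torus} Suppose that $s\cdot\gamma$ is defined and $|s(\chi_i)|\leq C$ for all $i$, where $C\geq1$. An invariant subset containing an $\e$-copy of $\gamma$, with $\e<1/C$, contains a $C\e$-copy of $s\cdot\gamma$. The embedding $\iota$ is the same, up to an enlargement of $\K$ which does not depend on $s$.
\end{lemm}

{\it Proof:} Let $x\in Z$ be the copy; we omit $\iota$ from the notation. Lift the $z_i$ to coordinates on the residue class of $x$, and let $\tilde g$ be a lift of $g$. It acts on $A=\K^\circ[[z_1,\dots,z_d]]$, preserving the ideal $I=(\pi,z_1,\dots,z_d)$, for which $A$ is complete.

Each $A/I^n$ is killed by a product of operators $\tilde g-\chi^\sharp$ with $\chi\in\Gamma$. The differences of distinct $\chi^\sharp$ are units. So the generalized eigenspaces form a $\Gamma$-grading of the ring $A/I^n$, and the projectors are polynomials in $\tilde g$. In the limit we get projectors $p_\chi$ on $A$. The functions $\tilde z_i=p_{\chi_i}(z_i)$ are congruent to $z_i$ modulo $\pi$, so they are coordinates. For $u\in A$, the series $p_\chi(u)$ collects the monomials $\tilde z^\alpha$ of $u$ with $\prod\chi_i^{\alpha_i}=\chi$.

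Let $u\in A$ be an equation of $Z$. All the $\tilde g^n(u)$ vanish at $x$, hence so do all the $p_\chi(u)$. Let $x'$ be the point with $\tilde z_i(x')=s(\chi_i)^\sharp\tilde z_i(x)$. It is a $C\e$-copy of $s\cdot\gamma$, and
$$u(x')=\sum_\chi s(\chi)^\sharp\,p_\chi(u)(x)=0.$$
Thus $x'\in Z$.

\medskip

We now combine these operations. Let $E$ contain $\kappa((t))$, with $|t|<1$. A {\it family} is an analytic map $\phi$ from the closed unit polydisc of dimension $d$ over $E$ to a residue class of $\bar X$, with non-zero Jacobian at the origin. All the arcs $\phi(c)$ have the same center. To {\it shrink} the family around $c_0\in\kappa[t]^d$ is to replace it by $c\mapsto\phi(c_0+t^Nc)$ with $N$ large.

\begin{prop}\label{induction} Let $\phi$ be a family whose center $\eta$ is good and has an orbit meeting no degenerate subvariety. Then $\phi(c)$ is stable for some $c\in\kappa[t]^d$.
\end{prop}

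{\it Proof:} We use descending induction on the dimension of the closure of $\eta$. The case of dimension $d$ has been noted above. The hypothesis on $\eta$ is inherited by every generization of a point $f^n(\eta)$.

{\it Step 1: reaching a periodic subvariety.} The closures of the sets $\{f^n(\eta)\mid n\geq N\}$ stabilize, and $f$ permutes the generic points of the resulting closed set. Let $Y$ be one of its components. It is a periodic subvariety containing some $f^n(\eta)$, so its dimension $r$ is at least that of the closure of $\eta$. Choose $\omega$ such that every non-empty open subset of $Y$ contains $f^n(\eta)$ for $\omega$-almost all $n$.

The maps $f^n$ are isometries on our residue class. So, after shrinking, $\lim_\omega f^n\circ\phi$ is a family centered at the generic point of $Y$. By Lemma \ref{limit} we may replace $\phi$ by this family. If $Y=\bar X$ we are done. Otherwise $Y$ is non-degenerate.

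Take $K$, $a$, $g$ from Lemma \ref{galois}, and choose the eigencoordinates so that $Y$ is given by $z_{r+1}=\dots=z_d=0$. Choose a homomorphism $w:\Gamma\to\Z$ such that $w_i=w(\chi_i)$ is non-zero for some $i>r$, and put $W=\max|w_i|$. Enlarge $E$ and embed $K$ into $E^\circ$ in such a way that the reduction $y$ of our arcs is generic in $Y$ over $K$. Fix \'etale coordinates $u=(u_1,\dots,u_d)$ near the generic point of $Y$, defined over $\kappa$, such that $Y$ is given by $u_{r+1}=\dots=u_d=0$.

After shrinking, $u\circ\phi$ is an isometric automorphism of the polydisc followed by an invertible affine map. So there is $0<\rho<1$ such that the image of the residue class of any $c$ contains the open ball of radius $\rho$ around $u(\phi(c))$. There is also $\beta<1$ with $|u_i\circ\phi|\leq\beta$ for $i>r$. Both properties persist when $E$ is enlarged. Fix $n\geq2$ with $\beta^n<\rho^W$.

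{\it Step 2: making the tangential coordinates small.} The orbit of $a$ is dense in $Y_K$. So there is a limit iterate $F$ at $a$, defined over an ultrapower $L$ of $K$, whose target $b$ is generic in $Y$ over $K$. Let $q$ be the truncation in degrees $<n$ of $u\circ F$, viewed as a polynomial map in $z$. Let $P$ be the $K$-variety with generic point $(b,q)$. It dominates $Y_K$.

Enlarging $E$, choose a coefficient field $K'\supset K$ of $E$ and a point $e\in P(K')$ above $y$ which is generic over $K$. It is a smooth point of $P$. Cutting by general hypersurfaces through $e$, we find a subvariety $Y'\subset P_{K'}$ of dimension $r$ which, at $e$, is smooth and quasi-finite over $Y$. Consider
$$\Psi:Y'\times\A^{d-r}\to\A^d,\qquad \Psi(b',q',\sigma)=q'(0,\sigma).$$
Its last $d-r$ components vanish for $\sigma=0$, and their Jacobian in $\sigma$ is invertible at $(e,0)$. Also $\Psi(b',q',0)=u(b')$. Hence $\Psi$ is quasi-finite at $(e,0)$, and so it induces a finite flat map of completed local rings. In particular it maps the residue class of $(e,0)$ onto that of $u(y)$.

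Let $\Sigma\subset\A^{d-r}$ be the proper subspace where the coordinates $\sigma_i$ with $w_i\neq0$ vanish. Choose a non-zero polynomial $Q$ vanishing on $\Psi(Y'\times\Sigma)$. The series $Q\circ u\circ\phi$ is not zero. Scale it to have norm one, and choose $c_0\in\kappa^d$ at which its reduction does not vanish. Put $\gamma=\phi(c_0)$. Then $Q$ has no zero at distance $<\rho$ from $u(\gamma)$.

Write $u(\gamma)=\Psi(b',q',\sigma)$, with $(b',q',\sigma)$ reducing to $(e,0)$. Then $|\sigma|=\max_{i>r}|u_i(\gamma)|\leq\beta$. Since $q'$ does not increase distances, $\sigma$ is at distance $\geq\rho$ from $\Sigma$.

The point $(b',q')$ has generic reduction, so it defines a $K$-embedding $K(P)\to E^\circ$. Enlarging $E$, extend it to $j:L\to E^\circ$. Then $j(F)$ is an isometry from $B(a)$ to the residue class of $\gamma$. Put $\zeta=j(F)^{-1}(\gamma)$. Its coordinates $\zeta_i=z_i(\zeta)$ differ from $(0,\sigma)$ by at most $\beta^n$. Replacing $w$ by $-w$ if necessary, we get
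$$|\zeta_i|<\rho^W\ \mbox{ for all } i\leq r,\qquad |\zeta_i|\geq\rho\ \mbox{ for some } i>r \mbox{ with } w_i>0.$$
By Lemma \ref{lift}, an invariant subset containing an $\e$-copy of $\phi(c)$ contains an $\e$-copy of $j(F)^{-1}(\phi(c))$. So we may replace $\phi$ by $j(F)^{-1}\circ\phi$, shrunk around $c_0$, and assume $\phi(0)=\zeta$.

{\it Step 3: leaving $Y$.} Let $R$ be the minimum of $|\zeta_i|^{-1/w_i}$ over all $i$ with $w_i>0$. The inequalities above show that $1<R\leq1/\rho$, and that the minimum is attained only at indices $i>r$. Choose $\tau_l\in E$ with $1\leq|\tau_l|<R$ and $|\tau_l|\to R$, and put $s_l(\chi)=\tau_l^{w(\chi)}$.

The numbers $|s_l(\chi_i)|$ lie between $R^{-W}$ and $R^W$. So, after shrinking, all the $s_l\cdot\phi$ are defined, and their limit $\phi'$ along a non-principal ultrafilter is a family. By Lemmas \ref{torus} and \ref{limit}, $\phi(c)$ is stable whenever $\phi'(c)$ is.

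A function defined over $\kappa$ which is invertible at the generic point of $Y$ has absolute value $1$ at every $s_l\cdot\zeta$, hence at $\phi'(0)$. On the other hand,
$$\max_{i>r}|u_i(s_l\cdot\zeta)|=\max_{i>r}|z_i(s_l\cdot\zeta)|\longrightarrow1.$$
So the closure of the center of $\phi'$ strictly contains $Y$, and the induction hypothesis applies to $\phi'$.

\medskip

{\it Proof of Theorem \ref{main}:} Let $E$ be the completed algebraic closure of $\kappa((t))$. Apply Proposition \ref{induction} to the family $c\mapsto y+tc$, written in \'etale coordinates. We get a stable arc $\gamma\in\bar X(\kappa[[t]])$ centered at $y$, and a corresponding $\e$. Choose $\tau\in k^\flat$ with $|\tau|=|t|^\nu$, where $\nu>0$ is so small that $\e^\nu\geq|\pi|$. Extend $t\mapsto\tau$ to $\iota:E\to k^\flat$. The points of $\X(k^\circ)$ which agree with $\iota(\gamma)$ up to $\e^\nu$ form a non-empty open set. Their orbits are well defined, and none of them lies in an invariant subset. Since the closure of an orbit is either invariant or equal to $X$, the theorem follows.

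\

Let us return to a variety $X$ over an algebraically closed field $k_0$ of characteristic zero. We may assume $X$ smooth and projective. Choose a non-empty open subset $U$ on which $f$ is regular and \'etale. From now on, periodic points and subvarieties are understood relative to $U$, as above.

Apply the preceding results to the constant model over the completed algebraic closure $k$ of $k_0((t))$. Here $\pi=0$, and one can take $\iota$ to be the identity. A stable arc with coefficients in $k_0$ then gives the following property.

\medskip

(D) {\it There are $\gamma\in X(k_0[[t]])$ and $N\geq1$ such that every point of $X(k_0[[t]])$ congruent to $\gamma$ modulo $t^N$ has well-defined orbit, Zariski-dense in $X_k$.}

\begin{coro}\label{conseq} Suppose that (D) holds. Then $f$ has a Zariski-dense orbit over every algebraically closed field strictly containing $k_0$, and $X$ contains a curve over $k_0$ whose iterated images are Zariski-dense. If $k_0=\bar\Q$ and $X$ is rationally connected, then rational points are potentially dense on $X$.
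\end{coro}

{\it Proof:} Truncating the \'etale coordinates of $\gamma$ gives a point algebraic over $k_0(t)$. This proves the first two statements. If $X$ is rationally connected, the jet of $\gamma$ is that of a morphism ${\mathbb P}^1\to X$, by weak approximation at places of good reduction \cite{HT}. This morphism and all its compositions with iterates of $f$ are defined over one number field, whose rational points are therefore dense.

\medskip

To relate degeneracy to multipliers, we use the following condition on $U$.

\medskip

(I) {\it The triple $(X,U,f)$ has a model over a finitely generated subring of $k_0$ such that each geometric fiber has finitely many periodic points of each period.}

\medskip

If $f$ is cohomologically hyperbolic, then (I) holds for $U$ small enough. This is due to Xie; let us recall why. Write $\lambda_i$ for the dynamical degrees, and put $\mu_i=\lambda_i/\lambda_{i-1}$, $\mu_{d+1}=0$. Let $H$ be ample and $0<\delta<1$. By \cite{X3}, Section 3, the divisor
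$$(f^{2m})^*H+(\mu_i\mu_{i+1})^mH-(\delta\mu_i)^m(f^m)^*H$$
is big for large $m$, on a model where these maps are regular. Take $i$ with $\mu_i>1>\mu_{i+1}$, and $\delta$ close to $1$. We get rational numbers $\alpha\geq0$ and $\beta>1+\alpha$ such that $(f^{2m})^*H+\alpha H-\beta(f^m)^*H$ is $\Q$-linearly equivalent to an effective divisor. Remove from $U$ the images of this divisor and of the exceptional locus, and spread out. For a curve of periodic points in any fiber, the degrees $d_j$ of $(f^{jm})^*H$ on it would form a positive periodic sequence with $d_{j+2}+\alpha d_j\geq\beta d_{j+1}$. Summing over a period gives a contradiction.

Call a periodic point {\it parabolic} if one of its multipliers is a root of unity. The first part of the next lemma is the lifting argument of Fakhruddin \cite{F}, also used in \cite{X3}.

\begin{lemm}\label{periodic} Suppose that (I) holds, and let $Y$ be a periodic subvariety.

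(1) Periodic points are Zariski-dense in $Y$.

(2) The orbit of a generic point of $Y$ is Zariski-dense in $Y$.

(3) If $Y$ is degenerate, parabolic points are Zariski-dense in $Y$.
\end{lemm}

{\it Proof:} Let $m$ be the period of $Y$, and let $V\subset Y$ be a small smooth open subset. Spread everything out over a regular finitely generated ring. By Hrushovski's theorem \cite{H}, in the form used in \cite{A}, a separable dominant rational self-map over a finite field has a periodic cycle inside any given non-empty open set. So a closed fiber of $V$ contains a cycle of $f^m$. The corresponding fixed point scheme is locally cut out in the model of $V$ by $\dim Y$ equations, and is quasi-finite over the base by (I). Therefore it meets the generic fiber. This proves (1), with whole cycles in $V$, and over any algebraically closed extension of $k_0$.

Let $a\in Y(K)$ be generic. As in Step 1 above, the closure of its $f^m$-orbit contains a periodic subvariety $Y_0\subset Y_K$ passing through an iterate of $a$. Periodic points are dense in $Y_0$, and by (I) they are defined over $k_0$. So $Y_0$ is defined over $k_0$. Since it contains a generic point of $Y$, it equals $Y_K$. This proves (2).

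If $Y$ is degenerate, we are therefore in case (ii). Let $Y'$ be the orbit closure of the conormal vector. Over a suitable $V$, its fibers are finite and contain non-zero vectors. At a point of a cycle contained in $V$, the return map permutes such a fiber, so it has a root of unity as an eigenvalue. This proves (3).

\begin{coro}\label{hyp} Suppose that $f$ is cohomologically hyperbolic or, more generally, that (I) holds for some $U$. If the parabolic points of $f$ are not Zariski-dense, then (D) holds. In particular, $f$ has a Zariski-dense orbit over every algebraically closed field strictly containing $k_0$.
\end{coro}

{\it Proof:} Shrink $U$ so that (I) holds and $U$ contains no parabolic point. By Lemma \ref{periodic}, there is no degenerate subvariety, and there is a periodic point, which is good. The proof of Theorem \ref{main} gives a stable arc centered at this point.

\medskip

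The hypothesis on parabolic points holds, for instance, if there is an absolute value on $k_0$ for which no multiplier of a cycle in $U$ has absolute value $1$. The argument also shows what must happen if (I) holds and (D) fails: the orbit of {\it every} good point then meets a proper periodic subvariety in which parabolic points are dense. For symplectic maps, a single periodic point can rule this out.

\begin{coro}\label{sympl} Suppose that (I) holds, that $d=2n$, and that $f$ preserves a closed rational two-form $\Omega$ which is regular and non-degenerate on $U$. Suppose that some periodic point $a$ has multipliers $\chi_1^{\pm1},\dots,\chi_n^{\pm1}$, where $\chi_1,\dots,\chi_n$ are multiplicatively independent. Then (D) holds.
\end{coro}

{\it Proof:} The return map $g$ at $a$ is liftable, by Lemma \ref{lift} with a principal ultrafilter. Choose eigencoordinates $z_i$, $z_{n+i}$ with eigenvalues $\chi_i$, $\chi_i^{-1}$. The formal subvariety $W=\{z_{n+1}=\dots=z_{2n}=0\}$ is $g$-invariant. Let $Y_1$ be its Zariski closure.

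Consider the family $\phi$ given by $z_i=t+t^3c_i$. Take $\xi_1,\dots,\xi_n\in E^\circ$ with residues algebraically independent over $k_0$, and $\tau_l\in E$ with $|t|<|\tau_l|<1$, $|\tau_l|\to1$. Put $s_l(\chi_i)=\tau_l\xi_i/t$. For a function $v$ regular at $a$ and defined over $k_0$, the number $|v(s_l\cdot\phi(0))|$ tends to $1$ if $v|_W\neq0$, and is at most $|t|$ otherwise. So the family $\lim_\omega s_l\cdot\phi$ is centered at the generic point of $Y_1$, which is good. By Lemmas \ref{torus} and \ref{limit} and Proposition \ref{induction}, it suffices to show that a periodic subvariety $Y\neq X$ is non-degenerate as soon as some member $Y_2$ of its cycle contains $Y_1$.

The form $\Omega$ and the germ of $Y_2$ at $a$ are preserved by a power of $g$, hence by its semisimple part. Since the $\chi_i$ are independent, they are preserved by the vector fields $D_i=z_i\partial_i-z_{n+i}\partial_{n+i}$. These fields commute, so the functions $\Omega(D_i,D_j)$ are constant. They vanish at $a$, so they are zero. On a formal branch of $Y_2$ containing $W$, the $D_i$ are generically independent. Thus the generic tangent space of $Y_2$ contains a Lagrangian subspace, and the same holds for $Y$. Consequently $\Omega$ turns conormal vectors of $Y$ into tangent vectors of $Y$.

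Suppose that $Y$ is degenerate. By Lemma \ref{periodic} we are in case (ii), and we obtain a non-zero, finitely-valued algebraic vector field on $Y$ which is invariant under an iterate of $f$. Take a cycle in the open set over which its branches are unramified, distinct and non-vanishing. A further iterate fixes a point of this cycle and preserves a branch there. It then fixes pointwise the formal trajectory of that branch through the point. This contradicts (I).

\medskip

For an example, take $f(x,y)=(y,\nabla V(y)-x)$ on $U=\A^{2n}$, where $V$ is a polynomial. Suppose that, for some positive weights, the leading part of $V$ has an isolated critical point and degree greater than twice each weight. The periodicity equations $\nabla V(y_j)=y_{j-1}+y_{j+1}$ then have no solution at infinity, so (I) holds. Corollary \ref{sympl} applies if $V$ has a critical point at $0$ whose Hessian has eigenvalues $\chi_i+\chi_i^{-1}$, with the $\chi_i$ multiplicatively independent.

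\

Finally we turn to the most degenerate situation, where the reduction of $f$ is the identity. Over a $p$-adic field, the interpolation theorem of \cite{BGT} shows that periodic points are then not dense, unless $f$ has finite order. This is how \cite{A} concludes. Xie (\cite{X2}, Conjecture 1.1) conjectured the same for every analytic automorphism of $\bar\F_p[[t]]^r$ congruent to the identity modulo $t$.

\begin{theo}\label{example} For every prime $p$, there is an analytic automorphism $f$ of $\bar\F_p[[t]]^2$, congruent to the identity modulo $t$ and of infinite order, such that every point algebraic over $\bar\F_p(t)$ is periodic. In particular its periodic points are dense.
\end{theo}

As in the method of Anosov and Katok \cite{AK}, $f$ will be a limit of maps of finite order. Let $R=\bar\F_p[[t]]\langle a\rangle$ and $A=R\langle x\rangle$ be the rings of restricted power series. All homomorphisms below are $R$-linear. Let $\Delta\in tR$ be non-zero. Call an automorphism $g$ of $A$ {\it $\Delta$-free of order $q$}, where $q$ is a power of $p$, if $g\equiv{\rm id}\pmod t$, $g^q={\rm id}$, and $g^ix-x$ divides a power of $\Delta$ for $0<i<q$. We need two standard facts.

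(a) Let $G$ be a $p$-group of automorphisms of $A$ congruent to the identity modulo $t$, and let $u=\prod_{g\in G}gx$. Then $A^G=R\langle u\rangle$, and $du/dx$ is a unit times $\prod_{g\neq1}(x-gx)$. Indeed $u\equiv x^{|G|}\pmod t$, so $A$ is free of rank $|G|$ over the normal ring $R\langle u\rangle$. The polynomial $\prod(T-gx)$ has coefficients in $R\langle u\rangle$ and is congruent to $T^{|G|}-u$ modulo $t$. Differentiating the equation it gives for $T=x$ yields the second assertion.

(b) (Hensel's lemma.) Let $u\in R\langle x\rangle$ be such that $du/dx$ divides $\Delta^e$. Let $\theta$ be a homomorphism from $R\langle x\rangle$ to a ring $B$ of restricted power series over $R$, and let $\eta\in\Delta^NB$ with $N>2e$. Then there is a unique homomorphism $\theta'\equiv\theta\pmod{\Delta^{e+1}}$ with $\theta'(u)=\theta(u)+\eta$. Moreover $\theta'\equiv\theta\pmod{\Delta^{N-e}}$.

\begin{lemm}\label{step} Let $g$ be $\Delta$-free of order $q$, and let $M\geq1$. There is an automorphism $g'\equiv g\pmod{\Delta^M}$ which is $\Delta$-free of order $pq$.
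\end{lemm}

{\it Proof:} Put $\e=\Delta^N$ with $N$ large. In this proof, ``close'' means congruent modulo $\Delta^{N-c}$, and ``bounded'' means bounded by $c$, for a constant $c$ independent of $N$.

Let $u=\prod_{i<q}g^ix$. By (a) and (b), there is a unique automorphism $h$ close to the identity with $h(u)=u+\e$. By uniqueness, $h$ has order $p$ and commutes with $g$. Let $y=\prod_{j<p}h^jx$ and $C=A^h=R\langle y\rangle$. The element $g^iy-y$ is close to $(g^ix-x)^p$. So for $0<i<q$ it divides a bounded power of $\Delta$, in $A$ and hence in $C$. By (a) applied to $C$, the same is true of $dv/dy$, where
$$v=\prod_{i<q}g^iy=u^p-\e^{p-1}u.$$

The element $b=y^{q-1}/\prod_{0<i<q}(y-g^iy)$ satisfies $\sum_{i<q}g^ib=1$. Hence $\alpha=b^p-b$ has trace zero, and
$$w=-\sum_{i<q}(\alpha+g\alpha+\dots+g^{i-1}\alpha)\,g^ib$$
satisfies $gw-w=b^p-b$. Both $b$ and $w$ lie in $C[1/\Delta]$, with bounded denominators.

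By (b), there is an automorphism $\psi$ of $C$, close to the identity, with $\psi^{-1}(v)=v+\e^pw$. Put $\bar g=\psi g\psi^{-1}$ and $\beta=\psi(b)$. Then
$$\bar g(v)=v+\e^p(\beta^p-\beta),\qquad \sum_{i<q}\bar g^i\beta=1.$$
Using (b) again, let $g'$ be the automorphism of $A$ close to $g$ with $g'(u)=u+\e\beta$. Then $g'(v)=v+\e^p(\beta^p-\beta)$. So $g'|_C$ and $\bar g$ are close homomorphisms $C\to A$ which agree on $v$, and by uniqueness they are equal. It follows that
$$g'^q(u)=u+\e\sum_{i<q}\bar g^i\beta=u+\e.$$
Since $g'^q$ is close to the identity, $g'^q=h$. Thus $g'^{pq}={\rm id}$.

If $q$ does not divide $i$, then $g'^ix-x$ is close to $g^ix-x$, so it is a unit multiple of it. If $i=jq$ with $0<j<p$, then $g'^ix-x=h^jx-x$ divides $h^ju-u=j\e$. So $g'$ is $\Delta$-free of order $pq$.

\medskip

{\it Proof of Theorem \ref{example}:} List without repetition the elements $a_1,a_2,\dots$ of $\bar\F_p[[t]]$ which are algebraic over $\bar\F_p(t)$. Put $\Delta_n=t\prod_{j\leq n}(a-a_j)$. Start from $g_0={\rm id}$. A $\Delta_{n-1}$-free automorphism is $\Delta_n$-free, so Lemma \ref{step} gives automorphisms $g_n$, $\Delta_n$-free of order $p^n$, with $g_n\equiv g_{n-1}\pmod{\Delta_n^n}$. They converge to an automorphism $g$ of $A$ congruent to the identity modulo $t$. Let $f$ be the corresponding automorphism of the bidisc, which preserves the coordinate $a$.

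On the disc $a=a_j$, the map $f$ coincides with the one given by $g_{j-1}$. Since $\Delta_{j-1}(a_j)\neq0$, it has order exactly $p^{j-1}$ there. So $f$ has infinite order, and every point whose first coordinate is algebraic is periodic.

\end{document}
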